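# On Scalar Products and the Completeness of Spinons in the Infinite Higher Rank Heisenberg Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Separation of variables and the nested Bethe ansatz give scalar products and form factors for finite $gl_n$ chains. To obtain correlation functions of the infinite chain, one must also know which states survive the thermodynamic limit and with which measure they are summed. We determine both for the antiferromagnetic $\mathcal Y(gl_n)$ chain in the fundamental representation, for every $n\ge2$. The ground state is taken to be any isotropic limit of the vertex operator states. We prove that its Hilbert space is exactly the space of neutral multi-spinon states. There are $n-1$ species of spinons, carrying the representations $\Lambda^a\mathbb C^n$ and Sutherland's dispersion relations. In the spinon rapidities the scalar product is diagonal and its measure is Lebesgue measure. It follows that the dynamical correlation function of any two local operators equals its absolutely convergent form factor series. No string hypothesis or assumption on Bethe roots is used.

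## 1. Introduction

The higher rank separation of variables (SoV) was initiated by Sklyanin [2] and reformulated in terms of conserved charges by Maillet and Niccoli [3]. A principal goal is the computation of form factors and correlation functions. Maillet, Niccoli and Vignoli [1] studied the first step, the decomposition of the identity, for the finite $gl_3$ chain. They showed that the SoV measure is not diagonal in general, and that it becomes diagonal when the fusion relations degenerate. Determinant formulae for many scalar products and form factors of finite chains are now available [4, 5, 6].

For the infinite antiferromagnetic chain

$$H=\sum_{j\in\mathbb Z}P_{j,j+1},\tag{1.1}$$

where $P$ is the permutation of $\mathbb C^n\otimes\mathbb C^n$, the corresponding decomposition of the identity is a classical prediction. Sutherland [7] found $n-1$ branches of excitations. Faddeev and Takhtajan [8], for $n=2$, and Kulish and Reshetikhin [9], in general, identified them as particles in the fundamental representations, now called spinons. These derivations assume a pattern for the complex Bethe roots.

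Completeness of spinons underlies the computations of the dynamical structure factor for $n=2$ [10, 11]; see also [12, 13]. For $n\ge3$ there are results on short range static correlations [14, 15] and numerical results on the dynamics [16]. For the gapped anisotropic chains, the particle picture was formulated in terms of vertex operators in [17, 18] and extended to higher rank in [19, 20]. A Plancherel theorem is known for the spin-$\frac12$ ferromagnet [21], whose ground state is a product state. We know of no published completeness proof for (1.1).

The absence of a gap is the main difficulty. A local operator could create infinitely many soft spinons, and spectral weight or multiplicity could change in the isotropic limit. We address the following question: *do the finite spinon configurations, with the predicted multiplicities, make up the whole Hilbert space of the infinite chain?*

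The answer is affirmative. The proof has two parts.

- In infinite volume the fusion relations, which in [1] hold at the inhomogeneities, hold for all spectral parameters. They force every joint eigenvalue of the transfer matrices to be a finite product of one-spinon factors.
- The inverse of a transfer matrix is singular at the spinon rapidities. Its leading singularity is computed exactly from a pole of the $R$-matrix. This gives a recursion for the spectral measure which removes one spinon at a time.

We use several earlier ideas: the description of states by type I vertex operators [17, 18], the classification of excitations by zeros and functional relations [22], Nakayashiki's mixed vertex operators [23], and Miki's relation between $L$-operators and vertex operators [24].

Section 2 constructs the transfer matrices and the ground state, and Section 3 states the results. Section 4 determines the spectrum. Section 5 computes the measure and completes the proof. The technical arguments at $q<1$ are given in three appendices.

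## 2. Transfer matrices of the $gl_n$ chain in infinite volume

### 2.1 $R$-matrices and vertex operators

Put
$$\beta=n/2,\qquad \Sigma=\{0\le\operatorname{Im}\xi\le\beta\},\qquad V_a=\Lambda^a\mathbb C^n,\qquad \bar a=n-a.$$
Indices $I,J$ run over orthonormal bases.

Let $q=e^{-\varepsilon}$ with $\varepsilon>0$ small. The algebra $U=U_q'(\widehat{sl}_n)$ has generators $e_l$, $f_l=e_l^*$ and $k_l=q^{h_l/2}$, for $l\in\mathbb Z_n$. The coproduct is $\Delta x=x\otimes k_l^{-1}+k_l\otimes x$ for $x=e_l,f_l$. The module $V_a(\xi)$ is $V_a$ with
$$e_l=e^{i\varepsilon\xi/\beta}E_{l,l+1},\qquad f_l=e^{-i\varepsilon\xi/\beta}E_{l+1,l}.$$

For $1\le a,b<n$, let $R^{ab}(u)\in\operatorname{End}(V_a\otimes V_b)$ be the $R$-matrix that fixes the product of highest vectors and, composed with the flip, intertwines $V_b(0)\otimes V_a(u)$ with $V_a(u)\otimes V_b(0)$. We use the following standard properties [19].

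- It satisfies the Yang–Baxter equation and is unitary for real $u$.
- Its poles are simple. Modulo $\pi/\varepsilon$ they are the points $ip$ with
$$p\in\mathcal P_{ab}=\{\tfrac12|a-b|+m:\ 1\le m\le\min(a,b,\bar a,\bar b)\}.$$
- $R^{ab}(u)=1+O(1/|u|)$ uniformly in $\varepsilon$, for bounded $\operatorname{Im}u$ and $1\le|\operatorname{Re}u|\le3\pi/4\varepsilon$. This follows by fusion from the case $a=b=1$.
- As $\varepsilon\to0$ it tends to the $GL_n$-invariant rational $R$-matrix. In particular $R^{11}(u)\to(u-iP)/(u-i)$, and $\Pi:=PR^{aa}(-i)$ tends to the orthogonal projector onto the irreducible component generated by the highest vector.

For $j\in\mathbb Z$, let $\mathcal F_j$ be the Hilbert completion of the level one module $V(\Lambda_{j\bmod n})$, with highest vector $u_j$. Let $D$ be $\varepsilon/\beta$ times the principal degree on $\mathcal F=\bigoplus_j\mathcal F_j$. All operators on $\mathcal F$ are taken $n$-periodic in $j$. An operator has *charge* $k$ if it maps each $\mathcal F_j$ to $\mathcal F_{j+k}$.

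We write $S_1(\eta)S_2(\xi)$ for the map $v\otimes w\mapsto S_v(\eta)S_w(\xi)$. A matrix placed on its right acts first on $v\otimes w$.

**Proposition 2.1.** *There are operators $S^a_v(\xi)$ of charge $a$, linear in $v\in V_a$, and a unitary $Z=S^n$ of charge $n$ with $ZS^a=(-1)^{(n-1)a}S^aZ$, having the following properties.*

*i) $S^a(\xi)=e^{i\xi D}S^a(0)e^{-i\xi D}$ is an intertwiner $\mathcal F\otimes V_a(\xi)\to\mathcal F$. It is unitary for real $\xi$, and $\|S_v^a(\xi)\|\le\|v\|$ on $\Sigma$.*

*ii) With $C:V_a\to V_{\bar a}$ the antiunitary Hodge map times a phase,*
$$\tilde S^a_v(\xi):=S^a_v(\bar\xi+i\beta)^*=Z^{-1}S^{\bar a}_{Cv}(\xi).\tag{2.1}$$

*iii) There are scalar functions $r_{ab}$ such that, with $\hat R^{ab}=r_{ab}R^{ab}$,*
$$S^a_1(\eta)S^b_2(\xi)=S^b_2(\xi)S^a_1(\eta)\,\hat R^{ab}_{12}(\eta-\xi).\tag{2.2}$$
*One has $\hat R^{aa}(0)=P$ and $\hat R_{12}(u)\hat R_{21}(-u)=1$.*

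*iv) In $-1<\operatorname{Im}u<\beta+1$ the matrix $\hat R^{ab}$ is holomorphic, and bounded on closed substrips uniformly in $\varepsilon$. The zeros of $r_{ab}$ there are simple and are the poles of $R^{ab}$. Up to constant phases, $r_{ab}$ converges as $\varepsilon\to0$. The limit has the same properties, its modulus tends to $1$ as $\operatorname{Re}u\to\pm\infty$, and*
$$r_{11}(u)=\frac{\Gamma(\frac{1-iu}n)\,\Gamma(1+\frac{iu}n)}{\Gamma(\frac{1+iu}n)\,\Gamma(1-\frac{iu}n)},\qquad r_{11}(\pm\infty)=e^{\pm i\pi(1-1/n)}.\tag{2.3}$$

This is the Hilbert space form of results of [19, 20]. Appendix A gives the details. Unitarity and (2.2) imply, for real $\xi$,
$$S_w(\xi)^*S_v(\eta)=\sum_{v',w'}\hat R(\eta-\xi)^{v'w}_{vw'}\,S_{v'}(\eta)S_{w'}(\xi)^*.\tag{2.4}$$

### 2.2 Transfer matrices and fusion relations

Let $\mathcal H^\varepsilon=\bigoplus_k\mathcal H^\varepsilon_k$ be the space of periodic operators on $\mathcal F$ with finite Hilbert–Schmidt norm per period, graded by charge. Let $\Omega$ be the unit vector proportional to $e^{-\beta D}$, and put $\varphi(y)=\langle\Omega,y\Omega\rangle$. Writing $S(\xi)^{-1}=e^{i\xi D}S(0)^*e^{-i\xi D}$, we have
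$$\Omega S(\xi)=S(\xi+i\beta)\Omega,\qquad\Omega\tilde S(\xi)=S(\xi)^{-1}\Omega.\tag{2.5}$$
The transfer matrices are
$$T_a(\xi)x=\sum_IS^a_I(\xi)\,x\,\tilde S^a_I(\xi),\qquad\xi\in\Sigma.$$
We also put $T_nx=ZxZ^{-1}$, so that $T_n=(-1)^{(n-1)k}$ in charge $k$.

**Proposition 2.2.** *The $T_a(\xi)$ are commuting contractions that fix $\Omega$ and are unitary on $\partial\Sigma$. Whenever the arguments lie in $\Sigma$,*
$$T_a(\xi)^*=T_nT_{\bar a}(\bar\xi+i\beta),\qquad T_a(\xi+\tfrac i2)\,T_1(\xi-\tfrac{ia}2)=T_{a+1}(\xi).\tag{2.6}$$
*Moreover, $S_1^a(\xi+\frac i2)S_2^1(\xi-\frac{ia}2)$ equals $S^{a+1}(\xi)$ composed with a map whose limit points, as $\varepsilon\to0$, are non-zero multiples of the wedge product.*

The proof is in Appendix A.

**Lemma 2.1.** *The vector $S^a(\xi)\Omega$ is holomorphic in $-\frac12<\operatorname{Im}\xi<2\beta$, and bounded on closed substrips uniformly in $\varepsilon$.*

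*Proof.* For $\operatorname{Im}\xi\ge0$ the bound follows from (2.5). The function $G(\eta)=\sum_I\varphi(S_I(0)^*S_I(\eta))$ is the Fourier transform of a positive measure. The Laplace transform of that measure is $G(2is)=\sum_I\|S_I(is)\Omega\|^2$.

By (2.4) and (2.5), $G$ is a combination of the functions $\langle\Omega\tilde S_{v}(\bar\eta),\Omega\tilde S_{w}(0)\rangle$ with coefficients from $\hat R(\eta)$. It therefore continues to $-1<\operatorname{Im}\eta\le0$ with uniform bounds. The Laplace transform of a positive measure converges up to its first singularity, which proves the claim. ∎

### 2.3 On the isotropic limit

Fix a sequence $\varepsilon\to0$ and a free ultrafilter on it. Let $\mathbf H$ be the ultraproduct of the $\mathcal H^\varepsilon$: bounded sequences of vectors, modulo null sequences, with the limiting scalar product. Uniformly bounded operators, identities between them, and holomorphy of uniformly bounded families all pass to $\mathbf H$. We keep the same symbols for the limits.

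Let $\mathcal A$ be the algebra generated by $Z^{\pm1}$ and the $S^a_v(\xi)$ with $\xi\in\Sigma$. By (2.1) it is closed under adjoints. Let $\mathcal D$ be the span of $\mathcal A\Omega\mathcal A$, and let $\mathcal H=\bigoplus_k\mathcal H_k$ be its closure in $\mathbf H$. We record three consequences of the preceding results.

1. Both $\Omega\mathcal A$ and $\mathcal A\Omega$ are dense in $\mathcal H$. Indeed $S(\xi)\Omega\in\Omega\mathcal A$ for $\beta\le\operatorname{Im}\xi\le2\beta$, so by Lemma 2.1 it lies in the closure of $\Omega\mathcal A$ for all $\xi\in\Sigma$. Taking adjoints gives the other statement.
2. Left and right multiplication by $S(\xi)$ on $\mathcal H$ are strongly continuous on $\Sigma$ and holomorphic inside. In particular $\mathcal H$ is separable.
3. Words in $S^1(\xi)$ and $S^1(\xi)^*$, with $\xi$ in any real interval, generate $\mathcal H$ from $\Omega$. Their von Neumann algebra contains every $S^1(\xi)$ by analytic continuation, and then every $S^a$ and $Z$ by Proposition 2.2.

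For an operator $X$ on the sites $1,\dots,m$, define with $a=1$
$$\pi(X)=S_1(0)\cdots S_m(0)\,X\,\big(S_1(0)\cdots S_m(0)\big)^*,\qquad\gamma_\eta(y)=\sum_IS_I(\eta)\,y\,S_I(\eta)^*.$$
For real $\eta$ we have $T_1(\eta)(yx)=\gamma_\eta(y)T_1(\eta)x$, and $\gamma_0$ shifts $X$ by one site. Conjugation by powers of $T_1(0)$ therefore extends $\pi$ to a representation of the whole chain on $\mathcal H_0$. The state
$$\omega(X)=\langle\Omega,\pi(X)\Omega\rangle\tag{2.7}$$
is translation invariant.

For $\varepsilon>0$, formula (2.7) is the trace formula of [18, 20], averaged over the $n$ ordered boundary conditions. Every limit point of those states arises from our construction.

## 3. The spinon decomposition

For $1\le a<n$ define
$$\mathcal E_a(\theta)=\frac{2\pi}n\,\frac{\sin(\pi a/n)}{\cosh(2\pi\theta/n)-\cos(\pi a/n)},\qquad p_a(\theta)=\int_\theta^\infty\mathcal E_a(\theta')\,d\theta'.$$
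Eliminating $\theta$ gives Sutherland's dispersion relations
$$\mathcal E_a=\frac{2\pi}n\,\frac{\cos(p_a-\pi\bar a/n)-\cos(\pi\bar a/n)}{\sin(\pi\bar a/n)},\qquad0<p_a<\frac{2\pi\bar a}n.$$

**Theorem 3.1.** *Let $n\ge2$ and let $\omega$ be any limit state (2.7). Then $\omega$ is a pure, translation invariant and $SU(n)$-invariant ground state of (1.1). Its GNS Hilbert space is $\mathcal H_0$, and there is an $SU(n)$-equivariant unitary map*
$$\mathcal H_0\cong\mathbb C\Omega\ \oplus\bigoplus_{m\ge2}\ \bigoplus_{\substack{1\le a_1,\dots,a_m<n\\ n\,\mid\,a_1+\dots+a_m}}L^2(\theta_1>\dots>\theta_m;\,d^m\theta)\otimes V_{a_1}\otimes\dots\otimes V_{a_m}.\tag{3.1}$$
*Under this map the Hamiltonian, normalized by $H\Omega=0$, is multiplication by $\sum_j\mathcal E_{a_j}(\theta_j)$. The lattice translation is multiplication by $\exp\big(i\sum_jp_{a_j}(\theta_j)\big)$.*

The theorem says both that no other excitations exist and that every predicted excitation occurs, with exactly the predicted multiplicity.

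For a local operator $X$, let $F_X^{\mathbf a}(\boldsymbol\theta)$ be the components of $\pi(X)\Omega$ in (3.1). These are its spinon form factors. Let $X(d,s)$ denote $X$ translated by $d$ sites and evolved for time $s$.

**Corollary 3.1.** *For all local $X,X'$,*
$$\omega\big(X^*X'(d,s)\big)=\overline{\omega(X)}\,\omega(X')+\sum_{m,\mathbf a}\int_{\theta_1>\dots>\theta_m}\!\!d^m\theta\;e^{i\sum_j(s\,\mathcal E_{a_j}(\theta_j)+d\,p_{a_j}(\theta_j))}\big\langle F_X^{\mathbf a}(\boldsymbol\theta),F_{X'}^{\mathbf a}(\boldsymbol\theta)\big\rangle .$$
*The series converges absolutely and uniformly in $(d,s)$. On $\Omega^\perp$ the Hamiltonian has spectrum $[0,\infty)$, and the joint energy-momentum spectrum is absolutely continuous. Hence every connected dynamical structure factor is an integrable function, and connected correlations tend to zero as $|d|+|s|\to\infty$.*

*Proof.* The series is Parseval's identity for (3.1), and the Cauchy–Schwarz inequality gives its convergence. Each velocity $\mathcal E_a'/p_a'$ is analytic and non-constant. Thus for $m\ge2$ the map from rapidities to total energy and momentum has rank two almost everywhere, which gives absolute continuity. The decay follows from the Riemann–Lebesgue lemma. ∎

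## 4. On the spectrum of the transfer matrices

Let $\mathcal X$ be the space of tuples $t=(t_1,\dots,t_n)$ of functions holomorphic in the interior of $\Sigma$, such that
$$|t_a|\le1,\qquad t_n=\pm1,\qquad\overline{t_a(u)}=t_n\,t_{\bar a}(\bar u+i\beta).$$
It is compact for locally uniform convergence. Polynomials in the values $t_a(u)$ are dense in $C(\mathcal X)$. By Proposition 2.2 the transfer matrices have a joint spectral measure on $\mathcal X$. We write $\mu_x$ for its value in a vector $x$, and $\mu$ for a scalar measure with the same null sets.

### 4.1 The inverse of a transfer matrix

Fix $a$, a real $\theta$ and $0\le\delta\le\frac12$. Put $\zeta=\theta-\frac i2+i\delta$. On $V_a\otimes V_a\otimes\mathcal H$ define, for $u\in\Sigma$,
$$\hat T_b(u)z=\sum_I\big(S^b_0(u)\mathbf R(u)\big)_I\,z\,\tilde S^b_I(u),\qquad\mathbf R(u)=\hat R^{ba}_{02}(u-\bar\zeta)\,\hat R^{ba}_{01}(u-\zeta),$$
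and $\hat T_n=T_n$. The legs $1,2$ are the two copies of $V_a$.

**Lemma 4.1.** *There is a linear bijection $N:\mathcal D\to V_a\otimes V_a\otimes\mathcal D$, with $Nx$ continuous in $(\theta,\delta)$, such that for $\delta>0$ and every polynomial $f$,*
$$\int\frac{f(t)}{|t_a(\bar\zeta)|^2}\,d\mu_x(t)=\big\langle Nx,\;P\hat R^{aa}(-i+2i\delta)\,f(\hat T)\,Nx\big\rangle.\tag{4.1}$$

*Proof.* Replace $\zeta,\bar\zeta$ by independent variables $\eta,\xi$ with $-\frac12\le\operatorname{Im}\eta\le0\le\operatorname{Im}\xi\le\frac12$. Define the bounded map
$$M(v\otimes w\otimes x)=S_w(\xi)\,x\,S_v(\eta+i\beta).$$
For real arguments, left multiplication by $A(\eta,\xi)=S_1(\eta)S_2(\xi)$ is unitary, and Proposition 2.1 gives
$$M=T_a(\bar\eta)^*A,\qquad T_b(u)M=M\hat T_b(u),\qquad A(\bar\xi,\bar\eta)^*A(\eta,\xi)=P\hat R(\eta-\xi).\tag{4.2}$$
The inverse of $M$ is then $Nx=\big(S_J(\xi)^*\,x\,\tilde S_I(\eta)\big)_{I,J}$.

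Let $x=y\Omega y'$ with words $y,y'$. Move $S(\xi)^*$ and $\tilde S(\eta)$ next to $\Omega$ by (2.4) and (2.2). All the $R$-matrix arguments that occur have imaginary part in $[-\frac12,\beta+\frac12]$. The central factor becomes $\Omega\tilde S(\xi)\tilde S(\eta)$. One more exchange, with coefficients $\hat R^{\bar a\bar a}(\xi-\eta)$, turns it into $\tilde S(\eta+i\beta)\Omega\tilde S(\xi)$. Now every vertex operator has its argument in $\Sigma$. So $Nx$ continues to the whole domain, continuously up to the boundary, and the identities $MN=1$ and $NM=1$ persist.

On $V_a\otimes V_a\otimes\Omega\mathcal A$, the expression $A=S_2(\xi)S_1(\eta)\hat R(\eta-\xi)$ continues to $\operatorname{Im}\eta>-\frac12$ by Lemma 2.1. The identities (4.2) continue with it, the last one as an identity of sesquilinear forms.

Take $\eta=\zeta$ and $\xi=\bar\zeta$ with $\delta>0$. Then $A$ is bounded, with $A^*A=P\hat R(-i+2i\delta)$, and
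$$x=T_a(\bar\zeta)^*ANx.$$
The normal operator $T_a(\bar\zeta)^*$ thus has dense range, so it is injective. The first two identities of (4.2) now give $T_b(u)A=A\hat T_b(u)$. Both sides of (4.1) equal $\langle ANx,f(T)ANx\rangle$. ∎

Formula (4.1) also holds for $\varepsilon>0$, with the same proof, when $x$ is a finite matrix in a homogeneous basis of each $\mathcal F_j$.

Since $r_{aa}$ has a simple pole at $-i$ and $A^*A\ge0$,
$$\frac\delta\pi\,P\hat R^{aa}(-i+2i\delta)\longrightarrow\kappa_a\Pi\quad(\delta\to0),\qquad\kappa_a>0,\quad\Pi\ge0.\tag{4.3}$$
The injective intertwiner $A$ shows that the $\hat T_b$ obey the fusion relation and $\hat T_b(u+i\beta)\hat T_{\bar b}(u)=\hat T_n$ for real $u$. It also shows that they preserve the form $A^*A$ for $u\in\partial\Sigma$. At $\delta=0$ they therefore obey the same relations and preserve the form $\Pi$.

### 4.2 Finite spinon configurations

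Define
$$\tau_{1a}(u)=\frac{\sinh\frac\pi n(u-\frac{ia}2)}{\sinh\frac\pi n(u+\frac{ia}2)},\qquad\tau_{ba}(u)=\prod_{l=1}^b\tau_{1a}\big(u+\tfrac i2(b+1-2l)\big).$$
Then $-i\tau_{1a}'/\tau_{1a}=\mathcal E_a$.

**Lemma 4.2.** *Let $t\in\mathcal X$ satisfy the fusion relation. Suppose that each $t_b$ is holomorphic across $\partial\Sigma$ and unimodular there, has no zero with $0\le\operatorname{Im}u<\frac12$, and has modulus tending to $1$ at both ends of every closed interior substrip. Then*
$$t_b(u)=c_b\prod_{j=1}^m\tau_{ba_j}(u-\theta_j),\qquad|c_b|=1,\quad\theta_j\in\mathbb R,\quad m<\infty.\tag{4.4}$$
*The $\theta_j$ with $a_j=a$ are the real zeros of $t_a(\cdot+\frac i2)$.*

*Proof.* By reflection the $t_b$ are meromorphic on $\mathbb C$. Fusion expresses $t_b$ through $t_1$ in the same way as $\tau_{ba}$ through $\tau_{1a}$. Hence, with $t_0=1$,
$$t_b(u+\tfrac i2)\,t_b(u-\tfrac i2)=t_{b-1}(u)\,t_{b+1}(u).$$
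This recursion determines all zeros and poles from those in $-\frac12<\operatorname{Im}u\le\frac12$. In that region $t$ has no poles and finitely many zeros, all on the upper line.

The tuple $(\tau_{ba})_b$ obeys the same recursion. Its only zero or pole in that region is the simple zero of $\tau_{aa}$ at $i/2$. Dividing $t$ by the corresponding factors leaves bounded zero-free functions on $\Sigma$. Their modulus is $1$ on $\partial\Sigma$ and tends to $1$ along the middle line. By the Poisson representation of the logarithm of the modulus, they are constant. ∎

**Proposition 4.1.** *On $\mathcal H$, almost every $t$ has the form (4.4). On $\mathcal H_k$ one has $t_1(\pm\infty)=e^{\pm i\pi k(1-1/n)}$.*

*Proof.* The transfer matrices are unitary on $\partial\Sigma$, so almost every $t_a$ is an inner function. By (4.1), the integral $\int|t_a(\theta+iy)|^{-2}d\mu_x$ is bounded for bounded $\theta$ and $0<y\le y_0<\frac12$.

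By Fubini's theorem $|t_a|^{-2}$ is locally integrable there for almost every $t$, so $t_a$ has no zeros with $0<y<\frac12$. By Fatou's lemma, the integral of $|t_a|^{-2}$ over an interval stays bounded along a sequence $y\to0$. So $t_a$ has no singular factor on $\mathbb R$ and continues across $\mathbb R$. The conjugation relation defining $\mathcal X$ gives the same conclusions at the upper boundary. This much of the proof also applies for $\varepsilon>0$.

Now take $x=y\Omega$, where $y$ is a word in $S^1(\xi_j)$ and $S^1(\xi_j)^*$ with real $\xi_j$. Move $S^b(u)$ through $y$, and use $R=1+O(1/|u|)$ and $T_b(u)\Omega=\Omega$. For $u\in\Sigma$ with large real part this gives
$$T_b(u)x=\chi_b(u)x+O(1/|u|),\qquad\chi_b(u)=\prod_jr_{b1}(u-\xi_j)^{\pm1},\tag{4.5}$$
with exponent $+1$ for each $S^1$ and $-1$ for each $S^{1*}$.

For $\mu_x$-almost every $t$, the holomorphic function $t_b/\chi_b-1$ is therefore square integrable over both ends of $\Sigma$. By the mean value property it tends to zero in interior substrips. Lemma 4.2 applies, and (2.3) gives the limits of $t_1$. The vectors $x$ used here are total in $\mathcal H$. ∎

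### 4.3 The states without spinons

The next lemma prevents spectral weight from escaping to infinite rapidity. It is proved in Appendix B.

**Lemma 4.3.** *Let $x_\alpha\in\mathcal H_0^\varepsilon$ be a finite bounded family. Suppose that, uniformly in $\varepsilon$, the functions $T_b(u)x_\alpha$ are Lipschitz on bounded real intervals and*
$$T_b(u)x_\alpha=\chi_b(u)x_\alpha+O\big((1+|u|)^{-1}\big),\qquad u\in\mathbb R,\quad|u|\le\pi/2\varepsilon,$$
*with $\chi_b$ independent of $\alpha$. Suppose also that some $\langle\Omega,x_\alpha\rangle$ has a non-zero limit. Then in $\mathbf H$ the projection of each $x_\alpha$ onto the vectors fixed by all $T_b(u)$, $u\in\mathbb R$, is $\langle\Omega,x_\alpha\rangle\Omega$.*

**Corollary 4.1.** *The subspace of $\mathcal H_k$ on which $m=0$ is $\mathbb CZ^{k/n}\Omega$ if $n\mid k$, and is zero otherwise.*

*Proof.* If $t_1$ is constant, Proposition 4.1 forces $n\mid k$. Multiplying by a power of $Z$, we may take $k=0$. Then $t=1$.

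By (2.4), $\mathcal H_0$ is spanned by vectors $yy'^*\Omega$, where $y,y'$ are words of equal length in $S^1$ with arbitrarily small real arguments. Fix the arguments and consider the family of all components. By (2.5), $y'^*\Omega$ equals $\Omega$ times a word in $\tilde S$. The exchange argument of (4.5) and Lemma 2.1 then give the two estimates required in Lemma 4.3. Finally, $\sum_I\varphi(y_Iy_I'^*)$ is close to $1$. So each of these vectors projects into $\mathbb C\Omega$. ∎

## 5. Scalar products in the spinon variables

### 5.1 The recursion for the measure

Appendix B shows that $\varphi$ is $SU(n)$-invariant in the limit. Thus $SU(n)$ acts unitarily on $\mathcal H$ through $S_v\mapsto S_{gv}$. The maps $T_b$, $\hat T_b$ and $N$ are equivariant.

The following result identifies the residue (4.3) with a single spinon. It is proved in Appendix C.

**Proposition 5.1.** *For each $a$ there are bounded equivariant maps*
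$$Y(\theta):V_a\otimes V_a\otimes\mathcal H\to V_a\otimes\mathcal H$$
*of charge $a$, with dense range and strongly continuous in $\theta$, such that at $\delta=0$*
$$Y^*Y=\Pi,\qquad Y\hat T_b(u)=s_b(u-\theta)\,T_b(u)Y.\tag{5.1}$$
*Here $s_b$ is $\tau_{ba}$ times a constant phase.*

At $\delta=0$ put
$$\Psi_a(\theta)=\kappa_a^{1/2}\,Y(\theta)N:\mathcal D\to V_a\otimes\mathcal H.$$
This map lowers the charge by $a$ and has dense range. Let $s_\theta t$ be the tuple $(s_b(\cdot-\theta)t_b)_b$. It is $t$ with one more spinon, of type $a$ and rapidity $\theta$.

**Proposition 5.2.** *Almost surely the rapidities of any given type are distinct. For $x\in\mathcal D$ and $F\in C_c(\mathbb R\times\mathcal X)$,*
$$\int\sum_{j:\,a_j=a}\frac{F(\theta_j,t)}{|t_a'(\theta_j+\frac i2)|^2}\,d\mu_x(t)=\int_{\mathbb R}\big\langle\Psi_a(\theta)x,\;F(\theta,s_\theta T)\,\Psi_a(\theta)x\big\rangle\,d\theta.\tag{5.2}$$

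*Proof.* Consider the positive measures
$$\nu_\delta=\frac\delta\pi\,\big|t_a(\theta+\tfrac i2-i\delta)\big|^{-2}\,d\theta\,d\mu_x(t).$$
By (4.1) and (4.3), their masses over a bounded $\theta$-interval stay bounded as $\delta\to0$. If $F$ is a function of $\theta$ times a polynomial in $t$, then (4.1), (4.3) and (5.1) show that $\nu_\delta(F)$ tends to the right side of (5.2). By density this holds for every $F$. Call the limit measure $\nu$.

Let $\mathcal O$ be the open set of pairs $(\theta,t)$ for which $t_a$ and $t_a'$ do not both vanish at $\theta+\frac i2$. Take $F\in C_c(\mathcal O)$ and $t$ of the form (4.4). The $\theta$-integral in $\nu_\delta(F)$ converges to the sum in (5.2), because a simple zero produces a Poisson kernel.

This integral is bounded uniformly in $t$ and small $\delta$. Indeed $|t_a|+|t_a'|$ is bounded below on the support of $F$, the derivative $t_a''$ is bounded, and all zeros near the line $\operatorname{Im}u=\frac12$ lie on that line. Dominated convergence proves (5.2) on $\mathcal O$.

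It remains to show that neither side charges the complement of $\mathcal O$. A multiple zero makes the $\theta$-integral diverge as $\delta\to0$, so such $t$ form a $\mu_x$-null set by Fatou's lemma. On the other side, for each $t$ of the form (4.4), only finitely many $\theta$ satisfy $(\theta,s_\theta t)\notin\mathcal O$. By Fubini's theorem, $\nu$ is carried by $\mathcal O$. ∎

### 5.2 Construction of the unitary map

Write $\mathcal H_k=\int^\oplus\mathcal H_t\,d\mu(t)$. Form the space of configurations with a marked spinon of type $a$:
$$\mathcal M_{k,a}=\int^\oplus\bigoplus_{j:\,a_j=a}\mathcal H_t\;d\mu(t).$$
By (5.2) and polarization, the assignment
$$\left(\frac{F(\theta_j,t)\,x(t)}{t_a'(\theta_j+\frac i2)}\right)_j\longmapsto F(\theta,s_\theta T)\,\Psi_a(\theta)x\tag{5.3}$$
is an isometry from $\mathcal M_{k,a}$ to $L^2(\mathbb R)\otimes V_a\otimes\mathcal H_{k-a}$.

This isometry is onto. The vector $\Psi_a(\theta)x$ depends continuously on the arguments of the words defining $x$. Hence a single countable set of vectors $x$ has total image under $\Psi_a(\theta)$ for every $\theta$. The map (5.3) is also equivariant and preserves the types and rapidities of the unmarked spinons.

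In the target space, the marked rapidity almost surely differs from all the others. We may therefore restrict to the case where the mark is on the largest rapidity. This identifies the $m$-spinon subspace of $\mathcal H_k$ with the part of
$$\bigoplus_aL^2(\mathbb R,d\theta_1)\otimes V_a\otimes\mathcal H^{(m-1)}_{k-a}$$
in which $\theta_1$ exceeds the other $m-1$ rapidities. Here $\mathcal H^{(m-1)}$ denotes the $(m-1)$-spinon subspace. Induction on $m$, Proposition 4.1 and Corollary 4.1 give (3.1).

On $\mathcal H_0$ we have $t_1(-\infty)=1$. Hence (4.4) gives
$$t_1(0)=e^{i\sum_jp_{a_j}(\theta_j)},\qquad-i\,\frac{t_1'(0)}{t_1(0)}=\sum_j\mathcal E_{a_j}(\theta_j).\tag{5.4}$$

### 5.3 Identification with the spin chain

*End of the proof of Theorem 3.1.* All vertex operators in this subsection have $a=1$.

**a) Local operators generate $\mathcal H_0$.** For real $\eta$, put $w_\eta=\sum_IS_I(\eta)S_I(0)^*$. This operator is unitary, and (2.2) reads
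$$w_\eta=\gamma_0(w_\eta)\,\pi\big(P\hat R(\eta)\big).$$
Iterating, $\gamma_0^k(w_\eta)^*w_\eta$ is a local operator for every $k$.

By (3.1) and (5.4), the only vectors of $\mathcal H_0$ fixed by $T_1(0)$ are the multiples of $\Omega$. The Cesàro averages of $\gamma_0^k(w_\eta)^*$ thus converge to $\overline{\varphi(w_\eta)}$ on $\Omega$. They commute with right multiplications, so they converge strongly on $\mathcal H$.

For small $\eta$ we have $\varphi(w_\eta)\ne0$. So $w_\eta$ belongs to the von Neumann algebra $\mathcal N$ generated by the operators on positive sites. Since
$$S(\xi_1)\cdots S(\xi_m)=w_{\xi_1}\gamma_0(w_{\xi_2})\cdots\gamma_0^{m-1}(w_{\xi_m})\,S(0)\cdots S(0),$$
the words $yy'^*$ from Corollary 4.1 belong to $\mathcal N$. Hence $\mathcal H_0$ is the GNS space of $\omega$.

**b) The Hamiltonian.** Let $\mathsf H\ge0$ be multiplication by $\sum_j\mathcal E_{a_j}(\theta_j)$. Let $X$ be supported in $[2,m-2]$. By (2.2), the operator $\gamma_\eta(\pi(X))$ is obtained by conjugating $X$ first with $R_{0m}(\eta)\cdots R_{01}(\eta)$ and then with $S_1(0)\cdots S_m(0)S_0(\eta)$.

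We have $PR^{11}(\eta)=1+i\eta(P-1)+O(\eta^2)$. To first order in $\eta$, the result of the first conjugation acts trivially on the leg $0$. Therefore
$$T_1(\eta)\pi(X)\Omega=T_1(0)\,\pi\Big(X+i\eta\sum_j[P_{j,j+1},X]\Big)\Omega+O(\eta^2).$$
By (5.4), $\pi(X)\Omega$ lies in the domain of $\mathsf H$, and $\mathsf H\pi(X)\Omega=\pi([H,X])\Omega$. Translation invariance extends this to all local $X$.

The local operators form a core for the generator of the dynamics [27, Theorem 6.2.4]. Hence $\omega$ is stationary and $\mathsf H$ is its GNS Hamiltonian. Since $\mathsf H\ge0$, it is a ground state.

**c) Purity.** For a ground state, the commutant of the representation commutes with $e^{is\mathsf H}$ [27, Proposition 5.3.19]. It therefore preserves $\ker\mathsf H=\mathbb C\Omega$. As $\Omega$ is cyclic, the commutant is trivial. ∎

## 6. Conclusions and perspectives

On a finite chain, the higher rank fusion relations lead to the non-diagonal SoV measure of [1]. In the infinite antiferromagnet the same relations become functional identities. The zeros of the transfer matrices are then spectral coordinates with a flat measure, and each zero carries one fundamental representation. This gives the full excitation spectrum and the convergence of the form factor expansions in every rank.

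Two questions are not treated here. First, the theorem applies to every isotropic limit of the vertex operator states. We have not proved that (1.1) has no other ground state, or that the ground states of finite rings converge to $\omega$. Second, the form factors are determined by the recursion (5.3), but we have not evaluated them in closed form. It would be useful to compare them with the thermodynamic limits of the determinants in [4, 5, 6].

## Appendix A. Proof of Propositions 2.1 and 2.2

Besides the properties of $R^{ab}$ listed in Section 2.1, we use the following known facts. A *finite vector* is one with finitely many homogeneous components.

**(F1)** [25] For finite-dimensional $W$, intertwiners from $V(\Lambda_k)$ to the formal completion of $V(\Lambda_j)\otimes W$ correspond, through their leading term, to vectors $w\in W$ of weight $\Lambda_k-\Lambda_j$ with $e_l^{1+\delta_{lj}}w=0$ for all $l$.

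For $W=V_a(\xi)$ and $k=j+a$, this space has dimension one. For a product of two fundamental modules it has dimension at most one, because that product is multiplicity free under the $U_q(sl_n)$ generated by the nodes $l\ne j$. By duality, invariant sesquilinear forms on $V(\Lambda_j)\otimes V_a(\xi)$ are also unique up to a scalar. We call these statements *uniqueness*.

**(F2)** [26, 19] The highest-to-highest matrix element of two such intertwiners for fundamental modules solves the $q$-KZ equation. As a power series in the ratio $z$ of spectral parameters, normalized so that $|z|=1$ for real rapidities, it converges for $|z|<1$.

**(F3)** [19] The wedge product is an invariant pairing $V_{\bar a}(\xi)\otimes V_a(\xi+i\beta)\to\mathbb C$. There are intertwiners
$$\wedge_q:V_1(\xi-\tfrac{ia}2)\otimes V_a(\xi+\tfrac i2)\to V_{a+1}(\xi)$$
that tend to the wedge product as $q\to1$.

**Unitarity.** Let $\Phi$ be the intertwiner of (F1) for $W=V_a(0)$. By (F3), the series for $\|\Phi u_{j+a}\|^2$ is a two-point function at $|z|=q^n$. By (F2) its terms decay exponentially.

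The $sl_2$-strings through degree $d$ have length $O(\sqrt d)$, so the generators grow subexponentially with $d$. Thus $\Phi$ maps finite vectors to normalizable ones. After normalization it is an isometry. By uniqueness its range projection is the identity. Put $S^a(0)=\Phi^*$.

We fix the phases in the different sectors by requiring covariance under the rotation of the Dynkin diagram, which acts on $V_a$ by cyclic permutation of the basis of $\mathbb C^n$. The rotation commutes with $R^{ab}$ and $\wedge_q$: it does so up to an $n$-th root of unity, and that root is $1$ by continuity from $q=1$. All proportionality constants below are therefore independent of $j$. On $V_n$ the rotation acts by $(-1)^{n-1}$, which gives $Z$ and its sign rule.

**Crossing.** Uniqueness and (F3) give (2.1) up to a constant. The constant has modulus one because
$$\sum_I\|S^a_I(i\beta)\Omega\|^2=\sum_I\|\Omega S^a_I(0)\|^2=1=\sum_I\|S^{\bar a}_I(0)^*\Omega\|^2.$$
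The three lines theorem, applied to matrix elements between finite vectors, gives the bound on $\Sigma$.

**Exchange.** Uniqueness gives (2.2) for real arguments, with $|r_{ab}|=1$, and also the two identities in iii). The relation
$$S_{w'}(0)^*S_v(u)S_w(0)=\sum_{v'}\hat R(u)^{v'w'}_{vw}S_{v'}(u)$$
continues $\hat R$ holomorphically to $\Sigma$. It also shows that $\hat R(u)$ is never the zero matrix, since $S(u)S(0)\ne0$. So the zeros of $r_{ab}$ in $\Sigma$ are exactly the poles of $R^{ab}$.

Compare (2.2) at $u+i\beta$ with (2.4), using (2.1). Up to a constant phase,
$$r_{ab}(u+i\beta)\,r_{\bar ab}(u)=\prod_{p\in\mathcal P_{\bar ab}}\frac{\sin\varepsilon(u+i(p-1))}{\sin\varepsilon(u+ip)}.\tag{A.1}$$
The right side is the diagonal element of $R^{b\bar a}(-u)$ on the highest vector times the lowest vector, as computed by fusion.

Thus $\log|r_{ab}|$ is the Green potential of known zeros plus the Poisson integral of known boundary values. These expressions converge as $\varepsilon\to0$. Reflection in $\mathbb R$ and (A.1) then give iv). The function (2.3) has the required zeros and boundary modulus, and equals $1$ at $u=0$.

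**Transfer matrices.** For real $\xi$, the maps $x\mapsto(x\tilde S_I(\xi))_I$ and $(x_I)\mapsto\sum_IS_I(\xi)x_I$ are unitary. Hence so is $T_a(\xi)$. It fixes $\Omega$ by (2.5).

When two transfer matrices with real arguments are exchanged, the left and right factors produce $\hat R$ and $\hat R^*$, which cancel. Formula (2.1) gives the first relation in (2.6) up to a constant, and applying it to $\Omega$ shows that the constant is $1$. Analytic continuation and the three lines theorem extend these statements to $\Sigma$.

Finally, uniqueness gives constants $c,c'$ with
$$S^a_1(\xi+\tfrac i2)\,S^1_2(\xi-\tfrac{ia}2)=c\,S^{a+1}(\xi)\wedge_q,\qquad S^a_1(\xi'-\tfrac i2)\,S^1_2(\xi'+\tfrac{ia}2)\wedge_q^*=c'S^{a+1}(\xi'),$$
where $\xi'=\bar\xi+i\beta$. These give the fusion relation with a factor $c\bar c'$. Applying it to $\Omega$ gives $c\bar c'=1$. The identity $T_{a+1}\Omega=\Omega$ bounds $\|S^{a+1}\|$ from below, so $c$ and $c'$ are bounded. Hence they are also bounded away from zero. ∎

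## Appendix B. Symmetry and control of large rapidities

### B.1 The $SU(n)$ symmetry

By the level one character formula [28, Chapter 12], the finite part $\lambda$ of the weight has, in the state $\varphi$, a discrete Gaussian distribution with bounded centre and variance $O(1/\varepsilon)$. Hence for each fixed weight $\nu$,
$$\|(q^{(\lambda,\nu)}-1)\Omega\|\to0.\tag{B.1}$$

A word of charge zero is an intertwiner $y:\mathcal F\otimes W\to\mathcal F$. Fix $l$ and drop it from the notation. If $hw=-2w$, then
$$e\,y_w=q\,y_w\,e+y_{ew}\,k.$$
Since $\Omega^2k^3e=q\,e\,\Omega^2k^3$, cyclicity of the trace gives $\varphi(k^3y_{ew}k)=0$. By (B.1), $\varphi(y_{ew})=0$ in the limit. For other weights of $w$ this holds by weight conservation. In the limit the $e_l$ act on $W$ classically and generate $sl_n$, so $\varphi$ is invariant.

### B.2 Proof of Lemma 4.3

**First step: for $\varepsilon>0$, the fixed vectors in $\mathcal H^\varepsilon_0$ are the multiples of $\Omega$.**

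Let $\mathcal F'$ be the closed span of the $\mathcal Au_j$. It is stable under $e^{itD}$. The vector $S^1(0)^*u_{j+1}$ is killed by $e_j$, while its leading term is not. It therefore has a non-zero component along $f_ju_j$, and so $f_ju_j\in\mathcal F'$. The intertwining relations now show that the finite vectors of $\mathcal F'$ are stable under $U$. Hence $\mathcal F'=\mathcal F$.

Let $K$ be a bounded operator of charge zero commuting with $\mathcal A$. Its Fourier components under $e^{itD}$ also commute with $\mathcal A$. Those that lower $D$ kill every $u_j$, so they vanish. Taking adjoints, $K$ commutes with $D$ and acts by a scalar on each $u_j$. These scalars agree because $S^1$ connects $u_j$ to $u_{j+1}$. So $K$ is a scalar.

For bounded $y$ of charge zero and real $u$, we have $T_b(u)(y\Omega)=\sum_IS_I(u)yS_I(u)^*\Omega$. By the mean ergodic theorem and weak compactness, the fixed part of $y\Omega$ is $K\Omega$, where $K$ is bounded and $\sum_IS_IKS_I^*=K$. Such a $K$ commutes with $\mathcal A$, which proves the claim.

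**Second step: a uniform inequality.** We show that for $x\in\mathcal H^\varepsilon_0$,
$$\|x-\langle\Omega,x\rangle\Omega\|^2\le C\sum_b\int_{-\pi/2\varepsilon}^{\pi/2\varepsilon}\|(T_b(u)-1)x\|^2\,du,\tag{B.2}$$
with $C$ independent of $\varepsilon$.

The modules $V_b(u)$ and $V_b(u+\pi/\varepsilon)$ are unitarily equivalent, so $T_b$ has period $\pi/\varepsilon$ on $\mathcal H_0^\varepsilon$. By the first part of the proof of Proposition 4.1, almost every $t_b$ is holomorphic across $\partial\Sigma$, and its zeros are at distance at least $\frac12$ from $\partial\Sigma$.

If $t_b$ is non-constant, it has a zero, at which $|t_b-1|^2=1$. The periodic Poisson kernel at that zero is bounded independently of $\varepsilon$. By subharmonicity and the conjugation relation, $\sum_b\int|t_b-1|^2du$ is bounded below.

If $t$ is constant and different from $1$, fusion shows that $t_1$ is a non-trivial $n$-th root of unity. The same lower bound then holds. Integrating over $t$ and using the first step gives (B.2).

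**Third step: the limit.** Pair the hypothesis of the lemma with $\Omega$. Since some $\langle\Omega,x_\alpha\rangle$ stays away from zero, $\chi_b=1+O((1+|u|)^{-1})$. Hence
$$\|(T_b(u)-1)x_\alpha\|\le\frac C{1+|u|}.$$
The same bound, and the Lipschitz bound, hold for $Qx_\alpha$ whenever $Q$ is a convex combination of products of transfer matrices with real arguments. So (B.2) for $Qx_\alpha$ passes to $\mathbf H$, with the integral taken over $\mathbb R$.

By the mean ergodic theorem, choose a sequence of such $Q$ for which $Qx_\alpha$ tends to the fixed part of $x_\alpha$. The right side of (B.2) tends to zero by dominated convergence. ∎

## Appendix C. Proof of Proposition 5.1

Let $B=[D,\cdot\,]$. The group $e^{i\theta B}$ shifts all spectral parameters by $\theta$. It preserves $\mathcal H$, and by Lemma 2.1 its orbits there are continuous, uniformly along the ultrafilter. It is therefore enough to construct $Y$ at $\theta=0$, where $\zeta=-i/2$.

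### C.1 First step: construction for $\varepsilon>0$

Let the leg of the universal $R$-matrix that contains the $e_l$ act on $\mathcal F$. This gives a bijective intertwiner on finite vectors [26],
$$L:\mathcal F^{\rm fin}\otimes V_a(-\tfrac i2)\to V_a(0)\otimes\mathcal F^{\rm fin}.$$
The shift $i/2$ is due to the level. One has $L=L_0+L_-$, where $L_-$ strictly lowers $D$. On vectors of weights $\lambda\otimes\nu$, the operator $L_0$ is the flip times $q^{-(\bar\lambda,\nu)}$, where $(\bar\lambda,\alpha_l)=\lambda(h_l)-1/n$.

The matrix $\Pi$ defines an invariant Hermitian form on $V_a(\frac i2)\otimes V_a(-\frac i2)$. By uniqueness there is a constant $c_\varepsilon$ such that
$$\big\langle S_2(\tfrac i2)^{-1}x,\;\Pi\,S_2(\tfrac i2)^{-1}x\big\rangle=c_\varepsilon\|Lx\|^2.\tag{C.1}$$

We claim that $c_\varepsilon$ stays bounded above and away from zero. The vector $z=S(\frac i2)^{-1}u_0=e^{-D/2}S(0)^*u_0$ has norm at most $1$. Moreover
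$$1=\|S(0)^*u_0\|^2\le\|z\|\,\|S(\tfrac i2)^*u_0\|\le\|z\|\,(\dim V_a)^{1/2}.$$
Take $x=u_0\otimes v$ in (C.1) and sum over a basis of vectors $v$. The left side becomes $\langle z,(\operatorname{tr}_1\Pi)z\rangle$, and $\operatorname{tr}_1\Pi$ tends to a positive scalar. The right side is asymptotic to $c_\varepsilon\dim V_a$. This proves the claim. Let $c>0$ be the limit of $c_\varepsilon$.

By (C.1), $L$ extends to the domain of $e^{D/2}$. The operator $S(\frac i2)$ maps that domain, tensored with $V_a$, onto that domain. Hence
$$Y=c_\varepsilon^{1/2}\,L_1S_2(\tfrac i2)$$
extends to a bounded surjective intertwiner with $Y^*Y=\Pi$. It acts on $\mathcal H^\varepsilon$ by left multiplication. Define
$$\Xi_v=Y\big(v\otimes S(\tfrac i2)^{-1}\Omega\big)=c_\varepsilon^{1/2}L_v\Omega\in V_a\otimes\mathcal H_0^\varepsilon.$$
The operator $L_-$ does not contribute to the trace. So (B.1) gives
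$$\langle\Omega,\Xi_v\rangle\to c^{1/2}v.\tag{C.2}$$

### C.2 Second step: the exchange relation

The quotient $W=(V_a\otimes V_a)/\ker\Pi$ is a unitary module, and $Y$ induces a unitary intertwiner $\mathcal F\otimes W\to V_a\otimes\mathcal F$. For real $u$, the Yang–Baxter equation shows that $\mathbf R(u)$ induces a unitary intertwiner exchanging $W$ and $V_b(u)$.

By uniqueness, transported through $L$, the bounded endomorphisms of $V_a\otimes\mathcal F_j$ are scalars. Hence
$$Y\,S^b_0(u)\,\mathbf R(u)=s_b(u)\,S^b_0(u)\,Y\tag{C.3}$$
for some phase $s_b(u)$. This gives (5.1).

Choose a unit vector $v$ and a vector $z$ with $Yz=v\otimes\Omega$. The formula $s_b(u)=\langle v\otimes\Omega,Y\hat T_b(u)z\rangle$ continues $s_b$, and with it (C.3), to $\Sigma$. By the remarks after (4.3), the tuple $s$ belongs to $\mathcal X$, is unimodular on $\partial\Sigma$, and satisfies the fusion relation.

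Apply (C.3) to the highest vector in all three legs. The corresponding component of $Y$ is an isometry, so taking norms gives
$$|r_{ba}(u-\tfrac i2)\,r_{ba}(u+\tfrac i2)|\le|s_b(u)|\le1.\tag{C.4}$$
By reflection, $s$ therefore converges near $\Sigma$ along the ultrafilter, and its limit satisfies the hypotheses of Lemma 4.2. By (C.4), the only possible zero on the line $\operatorname{Im}u=\frac12$ is a simple zero of $s_a$ at $i/2$.

This zero is present. For $b=a$ we have $\mathbf R(\frac i2)=\hat R_{21}(i)P_{02}$. Taking the residue of $\hat R_{12}(u)\hat R_{21}(-u)=1$ at $u=-i$ gives $\Pi\hat R_{21}(i)=0$. So the left side of (C.3) vanishes at $u=i/2$. By Lemma 4.2, the limit of $s_b$ is a phase times $\tau_{ba}$.

So far $Y$ is defined on the large space $\mathbf H$. The next two steps show that the limit neither loses nor gains multiplicity.

### C.3 Third step: the closure of the range contains $V_a\otimes\mathcal H$

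We have
$$T_b(u)\,\Xi_v=s_b(u)^{-1}\,Y\,\hat T_b(u)\big(v\otimes\Omega\tilde S(\tfrac i2)\big).$$
Exchange $\tilde S(\frac i2)$ with $\tilde S^b(u)$, as in (4.5). Together with Lemma 2.1 and (C.2), this shows that the components of the $\Xi_v$ satisfy the hypotheses of Lemma 4.3.

Hence $c^{1/2}v\otimes\Omega$ is a limit of vectors $Q\Xi_v$, with $Q$ as in Appendix B. By (5.1),
$$v\otimes\Omega=\lim_{k}Yz_k(v),\qquad z_k(v)\in V_a\otimes V_a\otimes\mathcal D,\tag{C.5}$$
where each $z_k$ is linear and equivariant in $v$. Multiplying on the right by $\mathcal A$ proves the assertion of this step.

It also follows that
$$Y^*(v\otimes\Omega)=\lim_k\Pi z_k(v)\in V_a\otimes V_a\otimes\mathcal H,\tag{C.6}$$
and that $Y^*$ is equivariant on $V_a\otimes\mathcal H$.

### C.4 Fourth step: $Y$ preserves $\mathcal H$

Taking Hilbert–Schmidt adjoints in (C.6), the entries of $\Omega Y$ lie in $\mathcal H$.

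The vectors $e^{izB}Y\Omega$ are uniformly bounded for $z\in\Sigma$. At $z=t+i\beta$ they equal $e^{itB}\Omega Y$. Convolve in $\operatorname{Re}z$ with a Gaussian. The result is an entire $\mathbf H$-valued function whose entries lie in $\mathcal H$ on the line $\operatorname{Im}z=\beta$, and hence everywhere. In the interior of $\Sigma$, Cauchy's estimates allow the Gaussian to shrink to a point. So the entries of $e^{izB}Y\Omega$ lie in $\mathcal H$ for $0<\operatorname{Im}z<\beta$.

Consequently
$$e^{izB}\Xi_v=\sum_J\big(e^{izB}Y_{vJ}\Omega\big)\,\tilde S_J(z+\tfrac i2)$$
has entries in $\mathcal H$ for $0<\operatorname{Im}z<\beta-\frac12$.

Since $L$ does not raise $D$, the norm of $e^{izB}\Xi_v$ increases with $\operatorname{Im}z$. This function is therefore holomorphic and uniformly bounded on the whole half-plane $\operatorname{Im}z<\beta-\frac12$. Continuing to $z=0$ gives $\Xi_v\in V_a\otimes\mathcal H$.

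Finally, take $b=a$ in (C.3). For generic $u\in\Sigma$,
$$s_a(u)\,S_0(u)\,\Xi_1\,\hat R_{01}(u+\tfrac i2)^{-1}=Y_{12}\,S_0(u)\,\hat R_{02}(u-\tfrac i2)\,S_2(\tfrac i2)^{-1}\Omega.$$
The left side has entries in $\mathcal H$. As $u\to i/2$, the right side tends to $Y_{10}\Omega$, because $\hat R(0)=P$ and $T_a(\frac i2)\Omega=\Omega$. So $Y\Omega$ has entries in $\mathcal H$.

Since $Y$ commutes with right multiplications, it maps $V_a\otimes V_a\otimes\mathcal H$ into $V_a\otimes\mathcal H$. By the third step its range is dense and it is equivariant. ∎
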